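\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{claim}{Claim}

\newcommand{\mo}{\triangleleft}
\newcommand{\po}{\mathcal{P}}
\newcommand{\qo}{\mathcal{Q}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\uhr}{\upharpoonright}
\newcommand{\fr}{{}^\frown}
\newcommand{\force}{\Vdash}
\DeclareMathOperator{\Ult}{Ult}
\DeclareMathOperator{\Code}{Code}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\Cf}{Cof}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\rank}{rank}
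\DeclareMathOperator{\GCH}{GCH}

\title{Realizing well-founded orders as the Mitchell order\\ from optimal assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the possible Mitchell orders at a cardinal $\kappa$ with $2^\kappa=\kappa^+$. They are the well-founded orders in which every element has at most $\kappa^+$ predecessors, and each of them can be forced from an assumption of consistency strength $o(\kappa)=\kappa^{++}$. When every element has at most $\kappa$ predecessors, it suffices to have a Mitchell-increasing sequence of normal measures as long as the rank of the order. The ground model need not be a core model.
\end{abstract}

\section{Introduction}

This paper concerns the problem of which partial orders can occur as the Mitchell order at a measurable cardinal. For normal measures $U,W$ on $\kappa$, the relation $U\mo W$ holds when $U$ belongs to $M_W\cong\Ult(V,W)$. Mitchell \cite{Mi74} proved that $\mo$ is a well-founded order. Let $\mo(\kappa)$ be the set of normal measures on $\kappa$ ordered by $\mo$, and let $o(\kappa)$ be its rank. An order $S$ is \emph{realized} at $\kappa$ if $S\cong\mo(\kappa)$. Counting gives two restrictions: there are at most $2^{2^\kappa}$ normal measures on $\kappa$, and each has at most $2^\kappa$ predecessors. We show that when $2^\kappa=\kappa^+$ there are no others.

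The first realization results came from inner models, which gave well-orders (Mitchell \cite{Mi74,Mi83}) and pre-well-orders (Baldwin \cite{Ba}). Cummings \cite{Cu} computed $\mo(\kappa)$ in generic extensions where it is far from linear. Witzany \cite{Wi} found an extension in which every well-founded order of size $\leq\kappa^+$ embeds into $\mo(\kappa)$. Friedman and Magidor \cite{FM} obtained every possible number of normal measures by forcing over $L[U]$.

The strongest realization theorems known to us are due to Ben-Neria. In \cite{BN1} he realized the \emph{tame} orders of size $\leq\kappa$ from less than $o(\kappa)=\kappa^+$. In \cite{BN2} he realized every well-founded order $S$ of size $\leq\kappa$. There the ground model is a core model $L[E]$, in which $\kappa$ carries a $\mo$-increasing sequence of $\rank(S)$ extenders, each strong past the first $|S|$ measurable cardinals above $\kappa$. He asked whether orders of size $\kappa^+$ can be realized, whether overlapping extenders are needed for the simplest non-tame orders, and what the consistency strength of a certain four-element order is.

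More recently, Kaplan \cite{Ka} showed, without inner model theory, how to split every normal measure of the ground model into a prescribed number of extensions. Since all the old measures survive, the applications by Apter, Kaplan and Poveda \cite{AKP} assume that there is a unique normal measure of order $0$ to begin with.

Our main idea is to attach to each normal measure $U$ its own stationary subsets of $\kappa^+$, and to arrange that $U$ extends to the final model only if a club $C_U$ has been shot through a certain pattern of these sets. The ultrapower by the extension of $W$ will contain $C_U$ just when $U=W$ or $U$ is meant to lie below $W$. This gives the following results.

\begin{theorem}\label{thm:main}
Assume $\GCH$, and suppose that every subset of $\kappa^+$ belongs to $M_U$ for some normal measure $U$ on $\kappa$. The following are equivalent for a well-founded order $S$ of any cardinality:
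\begin{enumerate}
\item every element of $S$ has at most $\kappa^+$ predecessors;
\item there is a cofinality-preserving generic extension in which $2^\kappa=\kappa^+$ and $\mo(\kappa)\cong S$.
\end{enumerate}
When these hold, the extension can be chosen to satisfy $\GCH$ if and only if $|S|\leq\kappa^{++}$.
\end{theorem}

\begin{theorem}\label{thm:rank}
Assume $\GCH$. Let $\kappa$ be measurable, and let $S$ be a well-founded order in which every element has at most $\kappa$ predecessors. Suppose there is a $\mo$-increasing sequence of normal measures on $\kappa$ of length $\rank(S)$. Then $\mo(\kappa)\cong S$ in a cofinality-preserving generic extension, which satisfies $\GCH$ if $|S|\leq\kappa^{++}$.
\end{theorem}

The assumption on $\kappa$ in Theorem \ref{thm:main} is the local capturing property $\mathrm{LCP}(\kappa,\kappa^+)$ of Habi\v{c} and Honz\'ik \cite{HH}. They show that it holds if $\kappa$ is $(\kappa+2)$-strong, so Theorem \ref{thm:main} contains the main theorem of \cite{BN2}. They also show that if $o(\kappa)\geq\kappa^{++}$, then it holds in a transitive model of $\GCH$. Taking $S=\kappa^{++}$ in the conclusion gives back $o(\kappa)=\kappa^{++}$, so the assumption has optimal consistency strength.

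Theorem \ref{thm:rank} is optimal for each individual order. Indeed, $\mo(\kappa)\cong S$ implies $o(\kappa)=\rank(S)$, and Mitchell's inner model \cite{Mi83} satisfies $\GCH$ and has a $\mo$-increasing sequence at $\kappa$ of length $\min(o(\kappa)^V,\kappa^{++})$. The two theorems answer the three questions of \cite{BN2}. Orders with an element that has more than $\kappa^+$ predecessors are reached here only by collapsing cardinals (Corollary \ref{cor:all}).

Both theorems follow from a result which turns a part of the Mitchell order into the whole of it. It discards unwanted relations as well as unwanted measures.

\begin{theorem}\label{thm:cut}
Suppose that $\kappa$ is measurable and $2^\lambda=\lambda^+$ for all infinite $\lambda\leq\kappa$. Let $\prec$ be a strict partial order on a set $\U$ of normal measures on $\kappa$, such that
\[
(\{U\in\U\mid U\prec W\},\prec)\in H(\kappa^{++})^{M_W}\quad\text{for every }W\in\U.
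\]
Then there is a generic extension, with the same cofinalities and the same continuum function, in which
\begin{enumerate}
\item each $U\in\U$ extends to exactly one normal measure $U^*$, and there are no other normal measures on $\kappa$;
\item $U^*\mo W^*$ if and only if $U\prec W$.
\end{enumerate}
\end{theorem}

Several ingredients come from earlier work. Nonstationary support, its fusion argument, and clubs which code themselves are due to Friedman and Magidor \cite{FM}. Removing a measure by destroying stationary sets below $\kappa$ but not at $\kappa$ is the idea of Ben-Neria's final cut \cite{BN1}. From Kaplan \cite{Ka} we take the generic choice of a label at each stage, and the use of Hamkins' gap forcing theorem in place of the core model. Fusion with full support is familiar from Jensen coding \cite{BJW}. The preparation in Section \ref{sec:main} is a variant of the constructions in \cite{KP,Cu,Wi}. The new ingredients are the independence lemma (Lemma \ref{lem:indep}) and the use of subproducts of coding posets to impose the order.

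Section \ref{sec:fusion} collects the facts we need about iterations. In Section \ref{sec:cut} we prove Theorem \ref{thm:cut}. In Section \ref{sec:main} we deduce Theorems \ref{thm:main} and \ref{thm:rank} and give some applications. Section \ref{sec:open} lists open questions.

As in \cite{BN2}, $q\geq p$ means that $q$ is stronger than $p$. A poset is $\lambda$-closed if increasing sequences of length $<\lambda$ have upper bounds. It is $\lambda$-distributive if any intersection of fewer than $\lambda$ dense open sets is dense. A \emph{measure} is a normal measure on $\kappa$. We write $j_U:V\to M_U$ for its ultrapower embedding and $[f]_U$ for $j_U(f)(\kappa)$. Since $M_W$ is closed under $\kappa$-sequences, if $U\mo W$ then $j_U\uhr M_W$ is the ultrapower embedding computed in $M_W$. In particular, $H(\kappa^{++})^{M_U}\subset M_W$. We fix the usual absolute coding of elements of $H(\nu^{++})$ by subsets of $\nu^+$, via pairing and transitive collapse. We use two published facts.

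\begin{fact}[L\'evy--Solovay \cite{LS}]\label{fact:LS}
After forcing with a poset of size $<\kappa$, every measure $U$ generates a measure whose ultrapower embedding extends $j_U$. If $\kappa$ was supercompact, it remains so.
\end{fact}

\begin{fact}[Hamkins \cite{Ha}]\label{fact:gap}
Let $V^*$ be obtained from $V$ by adding a Cohen real and then forcing with an $\omega_2$-closed poset. If $W$ is a normal measure in $V^*$, on any cardinal, then $W\cap V\in V$.
\end{fact}

\section{Iterations with Fusion}\label{sec:fusion}

From now on $\kappa$ is measurable, $2^\lambda=\lambda^+$ for all infinite $\lambda\leq\kappa$, and $I$ is the set of inaccessible cardinals below $\kappa$.

\begin{definition}[Fusion iteration]\label{def:fusion}
Let $\po=\la\po_\nu,\dot\qo_\nu\mid\nu<\kappa\ra$ be an iteration in which $\dot\qo_\nu$ is trivial for $\nu\notin I$. Suppose that for $\nu\in I$ it is forced that $\qo_\nu\subset H(\nu^{++})$ is $\nu$-closed and $\nu^+$-distributive, and that each nontrivial condition of $\qo_\nu$ has at most $\nu^+$ extensions. We call $\po$ a \emph{fusion iteration} if it is of one of the following types.
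\begin{itemize}
\item[(F)] $\po$ has full support, and each $\qo_\nu$, $\nu\in I$, is ordered by inclusion and closed under unions of increasing sequences of length $\leq\nu$.
\item[(N)] $\po$ has nonstationary support: the only restriction on a condition $p$ is that $\supp(p)\cap\lambda$ is nonstationary in $\lambda$ for every $\lambda\in I\cup\{\kappa\}$.
\end{itemize}
\end{definition}

Here $p(\nu)$ is a name which is forced to belong to $\dot\qo_\nu$, and $\supp(p)$ is the set of $\nu$ for which it is not the name of the trivial condition. We use names of small rank, so that $\po_\gamma\in V_\lambda$ for every inaccessible $\lambda>\gamma$. Thus $\po\subset H(\kappa^+)$ and $|\po|\leq\kappa^+$. For a generic $G\subset\po$, let $G_\gamma\subset\po_\gamma$ and $G(\nu)\subset\qo_\nu$ be the induced filters.

\subsection{Fusion}

Only the inaccessibility of $\kappa$ is used in this subsection, so the results also apply to $\po_\mu$ for $\mu\in I$.

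Write $q\geq_\gamma p$ if $q\geq p$ and $q\uhr\gamma=p\uhr\gamma$. Say that $q$ \emph{reduces} a dense open set $D\subset\po$ to $\gamma$ if $\{r\in\po_\gamma\mid r\fr(q\setminus\gamma)\in D\}$ is dense above $q\uhr\gamma$. This property passes to $\geq_\gamma$-extensions of $q$.

\begin{lemma}\label{lem:basic}
Let $\po$ be a fusion iteration, $\gamma<\kappa$, and $\lambda=\min((I\cup\{\kappa\})\setminus\gamma)$.
\begin{enumerate}
\item Every $\geq_\gamma$-increasing sequence of length $<\lambda$ has a $\geq_\gamma$-upper bound.
\item For every $p$ and every dense open $D$, some $q\geq_\gamma p$ reduces $D$ to $\gamma$.
\item Every sequence of ordinals of length $<\lambda$ in $V[G]$ belongs to $V[G_\gamma]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) At each $\beta\geq\gamma$ take a name for an upper bound of the $\beta$-th coordinates, using the trivial name if they are all trivial. The support is the union of fewer than $\lambda$ supports which agree below $\gamma$, so it is allowed.

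(2) Take a maximal antichain $A$ above $p\uhr\gamma$ such that for each $r\in A$ there is $q_r\geq p$ in $D$ with $q_r\uhr\gamma=r$. Let $q\uhr\gamma=p\uhr\gamma$. For $\beta\geq\gamma$, let $q(\beta)$ be a name which each $r\in A$ forces to equal $q_r(\beta)$, taking the trivial name if all $q_r(\beta)$ are trivial. The support is allowed because $|A|$ is smaller than every inaccessible above $\gamma$. Then $q\geq_\gamma p$, and $r\fr(q\setminus\gamma)\geq q_r$ for every $r\in A$.

(3) Use (1) and (2) to reduce to $\gamma$, one after another, the dense sets deciding the values of the sequence.
\end{proof}

A \emph{$\kappa$-model} is an elementary submodel $N$ of some large $H(\theta)$ with $\kappa\in N$, $|N|=\kappa$ and ${}^{<\kappa}N\subset N$. Then $V_\kappa\subset N$, and $N\cap\kappa^+$ is an ordinal of cofinality $\kappa$. If $\la N_\xi\mid\xi<\kappa^+\ra$ is a continuous chain of elementary submodels of size $\kappa$, with $\kappa\in N_0$ and ${}^{<\kappa}N_\xi\subset N_{\xi+1}$, then $N_\xi$ is a $\kappa$-model whenever $\cf(\xi)=\kappa$. Moreover, $N_\xi\cap\kappa^+=\xi$ for club many $\xi$.

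\begin{lemma}\label{lem:fusion}
Let $\po$ be a fusion iteration, $p\in\po$, and let $D_i$, $i<\kappa$, be dense open sets. Let $\epsilon=1$; in type (F) we also allow $\epsilon=0$. There are an increasing sequence $\la p_i\mid i\leq\kappa\ra$ with $p_0=p$ and a continuous increasing sequence $\la\nu_i\mid i<\kappa\ra$ in $\kappa$, such that the following hold for $q=p_\kappa$.
\begin{enumerate}
\item $p_{i+1}$ reduces $D_i$ to $\nu_i+\epsilon$, and $q\geq_{\nu_i+\epsilon}p_{i+1}$. In particular, $q$ reduces $D_\nu$ to $\nu+\epsilon$ for club many $\nu$.
\item In type (F) with $\epsilon=1$, if $i\in I$ and $\nu_i=i$, then $q\uhr i\force q(i)=\bigcup_{k<i}p_k(i)$.
\end{enumerate}
If $N$ is a $\kappa$-model containing $\po$, $p$ and each $D_i$, we can also have $p_i\in N$ for all $i<\kappa$.
\end{lemma}

\begin{proof}
Given $p_i$ and $\nu_i$, choose $p_{i+1}\geq_{\nu_i+\epsilon}p_i$ which reduces $D_i$ to $\nu_i+\epsilon$. In type (N) we also choose a club $E_i$ disjoint from $\supp(p_i)$, and at nonlimit $i$ we take $\nu_i\in\bigcap_{k\leq i}E_k$.

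At a limit $i\leq\kappa$ let $\nu_i=\sup_{k<i}\nu_k$. For $\beta<\nu_i$ let $p_i(\beta)$ be the eventual value of $p_k(\beta)$. For $\beta\geq\nu_i$ let $p_i(\beta)$ name an upper bound of $\la p_k(\beta)\mid k<i\ra$. We take the union in type (F), and the trivial name if all terms are trivial. A bound exists for $\beta>\nu_i$ because $i\leq\nu_i<\beta$. It exists for $\beta=\nu_i$ in type (F) by the extra closure. In type (N) all terms at $\beta=\nu_i$ are trivial, because $\nu_i\in E_k$ for $k<i$.

In type (N) we must check the support of $p_i$ at an inaccessible $\lambda$. If $\lambda<\nu_i$, then $p_i\uhr\lambda=p_k\uhr\lambda$ for some $k<i$. If $\lambda>\nu_i$, the support is contained in a union of fewer than $\lambda$ supports. If $\lambda=\nu_i$, it misses the club $\{\nu_k\mid k<i\}$, since coordinate $\nu_k$ is trivial in $p_k$ and is never changed afterwards.

Clauses (1) and (2) are immediate from the construction. Each step below $\kappa$ can be performed inside $N$, because ${}^{<\kappa}N\subset N$.
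\end{proof}

Suppose that $\epsilon=1$ and the $D_i$ enumerate the dense open sets in $N$. Then $q$ is \emph{$N$-generic}: it forces that $G\cap D\cap N\neq\emptyset$ for every dense open $D\in N$. Indeed, if $q\in G$ then $r\fr(p_{i+1}\setminus(\nu_i+1))\in D_i$ for some $r\in G_{\nu_i+1}$, and this condition belongs to $G\cap N$.

\begin{corollary}\label{cor:preserve}
Let $G$ be generic for a fusion iteration $\po$.
\begin{enumerate}
\item Every function from $\kappa$ to the ordinals in $V[G]$ has a name which consists of at most $\kappa$ pairs $(\check x,r)$, with $x$ a pair of ordinals and $r\in\po$.
\item $\po$ preserves stationary subsets of $\kappa^+\cap\Cf(\kappa)$.
\item $\po$ preserves cofinalities and the continuum function.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) If $\dot f\in N$, an $N$-generic condition forces that $\dot f$ equals $\{(\check x,r)\mid x,r\in N,\ r\force\check x\in\dot f\}$.

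(2) Given a condition and a name $\dot C$ for a club, take a $\kappa$-model $N$ containing both, with $N\cap\kappa^+$ in the given stationary set. An $N$-generic extension of the condition forces $N\cap\kappa^+\in\dot C$.

(3) We prove this for $\po_\mu$ by induction on $\mu\leq\kappa$. Successor steps are clear from the assumptions on $\qo_\nu$. At a limit $\mu$ we may assume that $I\cap\mu$ is unbounded in $\mu$. Then $|\po_\mu|\leq\mu^+$, so cofinalities above $\mu^+$, and the values $2^\lambda$ for $\lambda>\mu$, are preserved. By Lemma \ref{lem:basic}(3), every sequence of ordinals of length $<\mu$ in $V[G_\mu]$ appears at an earlier stage.

If $\mu$ is singular, it follows that no cofinality changes, and that $2^\mu=\mu^{\cf(\mu)}=\mu^+$ in $V[G_\mu]$. If $\mu$ is inaccessible, it remains to see that $\mu^+$ stays regular and $2^\mu=\mu^+$. Both follow from (1) for $\po_\mu$.
\end{proof}

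\subsection{Extending Measures}

Let $G$ be generic for a fusion iteration $\po$, and let $W\in V$ be a measure. Then $j_W(\po)_\kappa=\po\in H(\kappa^{++})^{M_W}$, and $j_W(p)\uhr\kappa=p$ for $p\in\po$. By Corollary \ref{cor:preserve}(1), $M_W[G]$ is closed under $\kappa$-sequences in $V[G]$, and every subset of $\kappa$ in $V[G]$ has a name in $H(\kappa^+)$.

\begin{lemma}\label{lem:liftF}
If $\po$ has type (F), then $W$ generates a measure in $V[G]$. Its ultrapower embedding extends $j_W$ and maps $G$ to the filter generated by $j_W[G]$.
\end{lemma}

\begin{proof}
Let $D=[\nu\mapsto D_\nu]_W$, where each $D_\nu\subset\po$ is dense open. By Lemma \ref{lem:fusion} with $\epsilon=0$ and genericity, there is $q\in G$ such that $j_W(q)$ reduces $D$ to $\kappa$. Choose $p\geq q$ in $G$ with $p\fr(j_W(q)\setminus\kappa)\in D$. Then $j_W(p)\in D$.

So $j_W[G]$ generates an $M_W$-generic filter $H$, and $j_W$ extends to $j:V[G]\to M_W[H]$. Every element of $M_W[H]$ has the form $j(f)(\kappa)$, so $j$ is the ultrapower embedding by its derived measure. If $\kappa\in j(\dot X^G)$, then $j_W(p)\force\kappa\in j_W(\dot X)$ for some $p\in G$. In that case $\{\nu\mid p\force\nu\in\dot X\}$ is a subset of $\dot X^G$ which belongs to $W$.
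\end{proof}

Now suppose that $\po$ has type (N), and let $V^*$ be a generic extension of $V[G]$ by a $\kappa^+$-distributive poset. Let $\qo^W\in M_W[G]$ be the poset used at stage $\kappa$ of $j_W(\po)$.

\begin{definition}[$W(g)$]
Suppose that $g\in V^*$ is $\qo^W$-generic over $M_W[G]$. Let $W(g)$ consist of the sets $\dot X^G\subset\kappa$, with $\dot X\in H(\kappa^+)$, for which there are $p\in G$ and a name $\tau\in M_W$ for a condition in $\qo^W$, such that $\tau^G\in g$ and
\begin{equation}\label{eq:Wg}
p\fr\tau\fr(j_W(p)\setminus(\kappa+1))\force\kappa\in j_W(\dot X).
\end{equation}
\end{definition}

\begin{lemma}\label{lem:liftN}
In this situation the following hold.
\begin{enumerate}
\item $W(g)$ is a measure in $V^*$ which extends $W$. The models $\Ult(V^*,W(g))$ and $M_W[G][g]$ have the same $H(\kappa^{++})$.
\item If $U\mo W$ and $h\in M_W[G][g]$ is $\qo^U$-generic over $M_U[G]$, then $U(h)$ belongs to $M_W[G][g]$ and is defined there uniformly from $U$ and $h$.
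\item Let $W'\in V^*$ be any measure extending $W$. If $f\in V$ and each $f(\nu)$ is a $\po_\nu$-name for an element of $H(\nu^{++})$, then
\[
[\nu\mapsto f(\nu)^{G_\nu}]_{W'}=([f]_W)^G.
\]
\item If $W'\in V^*$ is a measure extending $W$ and $g\subset[\nu\mapsto G(\nu)]_{W'}$, then $W'=W(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $\supp(p)$ is nonstationary, $j_W(p)(\kappa)$ is trivial. So the conditions on the left of \eqref{eq:Wg} generate a filter $H\supset j_W[G]$.

Let $D\in M_W$ be dense open in $j_W(\po)$. By Lemma \ref{lem:fusion} with $\epsilon=1$, there is $q\in G$ such that $j_W(q)$ reduces $D$ to $\kappa+1$. Since $G*g$ is generic over $M_W$, there are $p\geq q$ in $G$ and $\tau$ with $\tau^G\in g$ such that $p\fr\tau\fr(j_W(q)\setminus(\kappa+1))\in D$. Hence $H$ meets $D$.

Thus $j_W$ extends to $j:V[G]\to M_W[H]$, and $W(g)=\{X\mid\kappa\in j(X)\}$. Every function from $\kappa$ to $V[G]$ in $V^*$ belongs to $V[G]$, and every element of $M_W[H]$ has the form $j(f)(\kappa)$. Therefore $W(g)$ is a measure in $V^*$, and its ultrapower agrees with $M_W[H]$ below rank $j(\kappa)$. By Lemma \ref{lem:basic}(3) in $M_W$, the models $M_W[H]$ and $M_W[G][g]$ have the same subsets of $\kappa^+$.

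(2) The model $M_W$ computes $j_U(\po)$ and $j_U\uhr H(\kappa^+)$ uniformly from $U$, and the forcing relation for atomic formulas is absolute. So the definition of $U(h)$ can be carried out in $M_W[G][g]$.

(3) Let $i$ be the ultrapower embedding of $V^*$ by $W'$, and let $M'=\bigcup_\alpha i(V_\alpha)$, where $V_\alpha$ is computed in $V$. The map $k([f]_W)=i(f)(\kappa)$ is an elementary embedding of $M_W$ into $M'$. It fixes all ordinals $\leq\kappa$, hence all subsets of $\kappa$, and hence all ordinals below $\kappa^+$. It fixes $\kappa^+$ too, since $k(\kappa^+)=(\kappa^+)^{M'}\leq\kappa^+$. So it fixes all subsets of $\kappa^+$ in $M_W$, and therefore every element of $H(\kappa^{++})^{M_W}$.

In particular, $i(\po)_\kappa=k(\po)=\po$. The filter $i(G)_\kappa$ contains $G$, and so equals $G$. Thus $k$ extends to an elementary embedding $k:M_W[G]\to M'[G]$, which for the same reason fixes every element of $H(\kappa^{++})^{M_W[G]}$. The left side of the equation in (3) is $i(f)(\kappa)^G=k(([f]_W)^G)=([f]_W)^G$.

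(4) Suppose that \eqref{eq:Wg} holds, and write $\tau=[\nu\mapsto\tau_\nu]_W$. The set $A$ of $\nu\notin\supp(p)$ for which
\[
(p\uhr\nu)\fr\tau_\nu\fr(p\setminus(\nu+1))\force\nu\in\dot X
\]
belongs to $W$. By (3), the set $B=\{\nu\mid\tau_\nu^{G_\nu}\in G(\nu)\}$ belongs to $W'$. For $\nu\in A\cap B$ the displayed condition is in $G$, so $A\cap B\subset\dot X^G$. Hence $W(g)\subset W'$, and both are ultrafilters.
\end{proof}

\section{Cutting Down the Mitchell Order}\label{sec:cut}

In this section we prove Theorem \ref{thm:cut}. Fix $(\U,\prec)$ as in its statement. The relation $\prec$ is contained in $\mo$, so it is well-founded. We add a Cohen real $z$ and then force with three posets.
\begin{enumerate}
\item $\po^1$ attaches to each measure $W$ a coloring $a_W$ of $\kappa^+$. The colorings of distinct measures are independent.
\item $\po^2$ makes it impossible to extend $W$ unless there is a club in $\kappa^+$ which obeys $a_W$.
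\item $\po^3$ adds one such club for each $W\in\U$.
\end{enumerate}
The successive extensions of $V[z]$ are denoted by $V^1$, $V^2$, $V^3$. All three posets will be $\omega_2$-closed, so Fact \ref{fact:gap} applies to $V\subset V^1$ and to $V\subset V^3$.

\subsection{The Poset $\po^1$}

\begin{definition}[Colorings, $\po^1$, $a_W$]
For $\nu\in I\cup\{\kappa\}$, a \emph{$\nu$-color} is either the symbol $*$ or a triple in $\nu^+\times2\times2$. A \emph{$\nu$-coloring} is a function from $\nu^+$ to the $\nu$-colors.

In $V[z]$, let $\po^1$ be the fusion iteration of type (F) in which $\qo_\nu$ consists of the partial functions of size $\leq\nu$ from $\nu^+$ to the $\nu$-colors. Let $G^1$ be generic, $V^1=V[z][G^1]$, and let $a(\nu)=\bigcup G^1(\nu)$ be the generic $\nu$-coloring. For a measure $W\in V^1$, let $a_W$ be the $\kappa$-coloring $[a]_W$.
\end{definition}

By Fact \ref{fact:LS} and Lemma \ref{lem:liftF}, every measure of $V$ generates a measure in $V^1$. By Fact \ref{fact:gap}, these are all the measures of $V^1$, and every measure of $V^3$ will extend one of them. We identify each measure of $V$ with the measures it generates in $V[z]$ and $V^1$.

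The assumption on $(\U,\prec)$ still holds in $V^1$. Indeed, the ultrapower of $V^1$ by $W$ contains the original ultrapower and all subsets of $\kappa$ in $V^1$, so it can replace each $U\prec W$ by the measure that $U$ generates.

\begin{lemma}\label{lem:indep}
In $V^1$, let $W$ and $U_\eta$, $\eta<\kappa^+$, be measures, and let $v$ be a $\kappa$-color. Then there are stationarily many $\xi\in\kappa^+\cap\Cf(\kappa)$ such that
\[
a_W(\xi)=v,\quad\text{and}\quad a_{U_\eta}(\xi)=*\ \text{ for every }\eta<\xi\text{ with }U_\eta\neq W.
\]
\end{lemma}

\begin{proof}
Work in $V[z]$. Let $p\in\po^1$, let $\dot C$ name a club in $\kappa^+$, and let each $\dot U_\eta$ name a measure of $V[z]$. Take a $\kappa$-model $N$ containing $\po^1$, $p$, $W$, $\dot C$ and $\la\dot U_\eta\mid\eta<\kappa^+\ra$, and let $\xi=N\cap\kappa^+$. Apply Lemma \ref{lem:fusion} with $\epsilon=1$ to the dense open sets in $N$. We obtain $p_i\in N$, $i<\kappa$, and an $N$-generic $q\geq p$. The condition $q$ forces that $\xi\in\dot C$, and that $\dot U_\eta\in N$ for all $\eta<\xi$.

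Let $U\in N$ be a measure. By Lemma \ref{lem:fusion}(2) and the elementarity of $j_U$,
\[
q\force j_U(q)(\kappa)=\bigcup_{i<\kappa}j_U(p_i)(\kappa).
\]
Each $j_U(p_i)(\kappa)=[p_i]_U$ belongs to $N$, and names a function whose domain is a bounded subset of $\kappa^+$. Since $q$ is $N$-generic, it forces that this domain is contained in $\xi$. Hence
\begin{equation}\label{eq:free}
q\force\xi\notin\dom(j_U(q)(\kappa))\quad\text{for every measure }U\in N.
\end{equation}

For each measure $U\neq W$ in $N$, pick a set in $W\setminus U$. Let $X\in W$ be a diagonal intersection of these at most $\kappa$ sets. Then $X$ belongs to no measure in $N$ other than $W$. Choose $h$ such that each $h(\nu)$ is a $\nu$-color, $[h]_W=v$, and $h(\nu)=*$ for $\nu\notin X$. Fix a bijection $\pi:\kappa\to\xi$, and let $f(\nu)<\nu^+$ be the order type of $\pi[\nu]$. Then $[f]_U=\xi$ for every measure $U$.

Define $r\geq q$ as follows. For $\nu\in I$, let $r(\nu)$ name $q(\nu)\cup\{(f(\nu),h(\nu))\}$ if $f(\nu)\notin\dom(q(\nu))$, and $q(\nu)$ otherwise. This is a condition because $\po^1$ has full support. By \eqref{eq:free}, $r$ forces that $(\xi,[h]_U)\in j_U(r)(\kappa)$ for every measure $U\in N$. By Lemma \ref{lem:liftF}, it forces that $j_U(r)(\kappa)\subset a_U$. So $r$ forces that $a_W(\xi)=v$, and that $a_U(\xi)=*$ for all other measures $U\in N$. Thus $r$ forces that $\xi\in\dot C$ is as required.
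\end{proof}

In particular, distinct measures have distinct colorings. For the rest of this section, $M_W$ and $j_W$ refer to the ultrapower of $V^1$.

\subsection{The Poset $\po^2$}

We write $\chi_y$ for the characteristic function of a set $y$.

\begin{definition}[$\Code(F)$]
Let $\nu\in I\cup\{\kappa\}$. An \emph{instruction} at $\nu$ is a pair $(b,y)$, where $b$ is a $\nu$-coloring and $y\subset\nu^+$. A closed set $c\subset\nu^+$ \emph{obeys} $(b,y)$ if for every $\xi\in c$ of cofinality $\nu$,
\[
b(\xi)=(i,e_0,e_1)\text{ and }i<\xi\quad\Longrightarrow\quad e_0=\chi_y(i)\text{ and }e_1=\chi_c(i).
\]
For a set $F$ of instructions, $\Code(F)$ consists of the functions $p$ such that $\dom(p)\subset F$ has size $\leq\nu$, and each $p(x)$ is a closed bounded subset of $\nu^+$ which obeys $x$. We let $q\geq p$ if $\dom(q)\supset\dom(p)$ and $q(x)$ end-extends $p(x)$ for all $x\in\dom(p)$.
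\end{definition}

Points of cofinality $<\nu$ are unconstrained. So $\Code(F)$ is $\nu$-closed, and any coordinate can be extended by an arbitrarily large successor ordinal. A generic filter gives, for each $x\in F$, a closed unbounded set which obeys $x$. The filter consists exactly of the conditions whose coordinates are initial segments of these sets. If $F'\subset F$, then $\Code(F')$ is a factor of $\Code(F)$.

\begin{definition}[$\po^2$]
In $V^1$, let $\po^2$ be the iteration of type (N) whose stage $\nu\in I$ is defined in $V^1[G^2_\nu]$ as follows. A \emph{label} is a set $\ell\subset\nu^+$ which codes a set $F$ of instructions at $\nu$. For such $\ell$, put
\[
F(\ell)=F\cup\{(a(\nu),\ell)\}.
\]
The label is \emph{admissible} if $\Code(F(\ell))$ is $\nu^+$-distributive. The poset $\qo_\nu$ consists of a trivial condition and all pairs $(\ell,p)$, where $\ell$ is admissible and $p\in\Code(F(\ell))$. We let $(\ell',p')\geq(\ell,p)$ if $\ell'=\ell$ and $p'\geq p$.
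\end{definition}

Since $|F(\ell)|\leq\nu^+$, an induction using Corollary \ref{cor:preserve} shows that $\po^2$ is a fusion iteration. Let $G^2$ be generic and $V^2=V^1[G^2]$.

The conclusion of Lemma \ref{lem:indep} holds in $V^2$ for every sequence $\la U_\eta\mid\eta<\kappa^+\ra\in V^2$ of measures of $V^1$. To see this, note that $|\po^2|\leq\kappa^+$, so the range of the sequence is covered by the range of some $\la U'_\eta\mid\eta<\kappa^+\ra\in V^1$. For club many $\xi$ we have $\{U_\eta\mid\eta<\xi\}\subset\{U'_\eta\mid\eta<\xi\}$. Now apply Lemma \ref{lem:indep} to the second sequence, and use Corollary \ref{cor:preserve}(2).

\begin{lemma}\label{lem:code}
In $V^2$, let $\A$ be a set of measures of $V^1$, let $y_U\subset\kappa^+$ for $U\in\A$, and let $F=\{(a_U,y_U)\mid U\in\A\}$.
\begin{enumerate}
\item $\Code(F)$ is $\kappa^+$-distributive and $\kappa^{++}$-c.c.
\item Let $C_U$, $U\in\A$, be the clubs added by $\Code(F)$ over $V^2$. In the extension, suppose that a club $C\subset\kappa^+$ obeys $(a_W,y)$, where $W$ is a measure of $V^1$ and $y\subset\kappa^+$. Then $W\in\A$, $y=y_W$ and $C=C_W$.
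\end{enumerate}
\end{lemma}

\begin{proof}
We index the coordinates by $\A$. The chain condition follows from $2^\kappa=\kappa^+$ and the $\Delta$-system lemma. The rest depends on the following claim.

\begin{claim}
Let $W$ be a measure of $V^1$, $p\in\Code(F)$, and let $v$ be a $\kappa$-color. Suppose that one of the following holds:
\begin{itemize}
\item $v=*$;
\item $W\notin\A$;
\item $W\in\dom(p)$ and $v=(i,\chi_{y_W}(i),\chi_{p(W)}(i))$ for some $i<\max p(W)$.
\end{itemize}
Let $D_\alpha$, $\alpha<\kappa$, be dense open sets, and let $\dot C$ name a club in $\kappa^+$. Then there are $q\geq p$ in $\bigcap_\alpha D_\alpha$ and $\xi\in\kappa^+\cap\Cf(\kappa)$ such that $a_W(\xi)=v$ and $q\force\xi\in\dot C$.
\end{claim}

To prove it, take a continuous chain $\la N_\xi\mid\xi<\kappa^+\ra$ of elementary submodels of size $\kappa$, with all the given objects in $N_0$ and ${}^{<\kappa}N_\xi\subset N_{\xi+1}$. Enumerate $\{W\}\cup(\A\cap\bigcup_\xi N_\xi)$ as $\la U_\eta\mid\eta<\kappa^+\ra$, allowing repetitions. Choose $\xi$ in the stationary set of Lemma \ref{lem:indep} such that $N=N_\xi$ satisfies $N\cap\kappa^+=\xi$ and $\A\cap N\subset\{U_\eta\mid\eta<\xi\}$.

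As $N$ is a $\kappa$-model and $\Code(F)$ is $\kappa$-closed, there is an increasing sequence $\la p_\alpha\mid\alpha<\kappa\ra$ of elements of $N$, starting with $p$, which meets every dense open set in $N$. By density, the union of the domains is $\A\cap N$, and for each $U\in\A\cap N$ the set $\bigcup_\alpha p_\alpha(U)$ is closed and unbounded in $\xi$. Put
\[
q(U)=\bigcup_\alpha p_\alpha(U)\cup\{\xi\}\qquad(U\in\A\cap N).
\]
We only need to check obedience at $\xi$. For $U\neq W$ it holds because $a_U(\xi)=*$. For $U=W$ it holds by the assumption on $v=a_W(\xi)$. So $q$ is a condition above every $p_\alpha$. It lies in every $D_\alpha$, and it forces that $\dot C$ is unbounded in $\xi$. This proves the claim.

The case $v=*$ gives distributivity. For (2), work in the extension and let
\[
T(v)=\{\xi\in\kappa^+\cap\Cf(\kappa)\mid a_W(\xi)=v\}.
\]
If $T(i,e_0,e_1)$ is stationary, it meets $C$ above $i$, and so $e_0=\chi_y(i)$ and $e_1=\chi_C(i)$. If $W\notin\A$, the claim shows that every $T(v)$ is stationary, which is therefore impossible. So $W\in\A$. The claim now shows that $T(i,\chi_{y_W}(i),\chi_{C_W}(i))$ is stationary for every $i<\kappa^+$. Hence $y=y_W$ and $C=C_W$.
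\end{proof}

\subsection{The Poset $\po^3$}

We now choose a label for each $W\in\U$. The choice must be canonical, so that $M_W$ can find the labels of all the predecessors of $W$. Work in $V^1$, and fix a well-ordering $<^*$ of $V_\kappa$.

\begin{definition}[$F_W$, $\ell_W$]
By recursion on $W\in(\U,\prec)$, let
\[
F_W=\{(a_U,\ell_U)\mid U\prec W\},
\]
and let $\ell_W$ be the $j_W(<^*)$-least subset of $\kappa^+$ in $M_W$ which codes $F_W$.
\end{definition}

\begin{lemma}
For every $W\in\U$ we have $F_W\in H(\kappa^{++})^{M_W}$. Hence $\ell_W$ is well defined.
\end{lemma}

\begin{proof}
Suppose this holds for all $U\prec W$. The model $M_W$ contains $a$, $<^*$ and the order $(\{U\mid U\prec W\},\prec)$. It computes the ultrapowers of $V_\kappa$ correctly, so it contains the function $U\mapsto(a_U,j_U(<^*))$ on $\{U\mid U\prec W\}$. Since $\prec$ is transitive and decoding is absolute, $M_W$ can carry out the recursion below $W$, and it obtains the true values. So $F_W\in M_W$. In $M_W$ this is a set of at most $\kappa^+$ elements of $H(\kappa^{++})$.
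\end{proof}

\begin{definition}[$\po^3$]
In $V^2$, let $\po^3=\Code(\{(a_W,\ell_W)\mid W\in\U\})$. Let $G^3$ be generic and $V^3=V^2[G^3]$, and let $C_W$, $W\in\U$, be the generic clubs.
\end{definition}

By Lemma \ref{lem:code}(1), and since $|\po^3|\leq2^{\kappa^+}$, this poset preserves cofinalities and the continuum function. By Corollary \ref{cor:preserve}, so does the whole extension $V\subset V^3$.

\subsection{The Mitchell Order in $V^3$}

We apply Lemma \ref{lem:liftN} to $\po^2$ over $V^1$, with $V^*=V^3$. For a measure $W\in V^1$, the poset $\qo^W$ is defined in $M_W[G^2]$ like $\qo_\nu$, with $\kappa$ and $a_W$ in place of $\nu$ and $a(\nu)$.

The model $M_W[G^2]$ is closed under $\kappa$-sequences in $V^2$. So it computes $\Code(F)$ correctly for each set $F$ of instructions that it contains. If this poset is $\kappa^+$-distributive in $V^2$, it is also $\kappa^+$-distributive in $M_W[G^2]$. Lemma \ref{lem:code}(1) therefore has two consequences.

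First, for every $W$, a code for the empty set is an admissible label in $M_W[G^2]$. So $\qo^W$ is always nontrivial.

Second, if $W\in\U$ then $\ell_W$ is admissible in $M_W[G^2]$, and there
\[
F(\ell_W)=\{(a_U,\ell_U)\mid U\preceq W\}.
\]
Let $g_W\subset\qo^W$ be the filter determined by the label $\ell_W$ and the clubs $C_U$, $U\preceq W$. It is generic over $M_W[G^2]$. Define $W^*=W(g_W)$, which is a measure in $V^3$ extending $W$.

\begin{proposition}\label{prop:all}
Every measure in $V^3$ is $W^*$ for some $W\in\U$.
\end{proposition}

\begin{proof}
Let $W'\in V^3$ be a measure. As noted above, it extends a measure $W\in V^1$. By Lemma \ref{lem:liftN}(3), we have $[a]_{W'}=a_W$ and $\qo^W\subset[\nu\mapsto\qo_\nu]_{W'}$. So $\qo_\nu$ is nontrivial for $W'$-almost every $\nu$. For these $\nu$, the filter $G^2(\nu)$ selects a label and adds a club for each of the associated instructions.

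In $\Ult(V^3,W')$ these objects represent a set $\ell\subset\kappa^+$ which codes a set $F$ of instructions, and clubs $C'_x\subset\kappa^+$ which obey $x$, for $x\in F\cup\{(a_W,\ell)\}$. The ultrapower is closed under $\kappa$-sequences, so each $C'_x$ is a club obeying $x$ in $V^3$ as well.

Applying Lemma \ref{lem:code}(2) to $x=(a_W,\ell)$, we get $W\in\U$ and $\ell=\ell_W$. Hence $F=F_W$. Applying it again, we get $C'_{(a_U,\ell_U)}=C_U$ for every $U\preceq W$. Thus each nontrivial member of $g_W$ is a condition of $[\nu\mapsto\qo_\nu]_{W'}$ which has the selected label, and whose coordinates are initial segments of the generic clubs. So $g_W\subset[\nu\mapsto G^2(\nu)]_{W'}$, and $W'=W^*$ by Lemma \ref{lem:liftN}(4).
\end{proof}

\begin{proposition}\label{prop:order}
For $U,W\in\U$, we have $U^*\mo W^*$ if and only if $U\prec W$.
\end{proposition}

\begin{proof}
Suppose that $U\prec W$. Then $U,\ell_U\in M_W$. By transitivity $F(\ell_U)\subset F(\ell_W)$, so $g_U$ can be read off from $g_W$ in $M_W[G^2][g_W]$. By Lemma \ref{lem:liftN}(2), $U^*$ belongs to this model, and hence to its $H(\kappa^{++})$. Lemma \ref{lem:liftN}(1) gives $U^*\mo W^*$.

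Suppose now that $U^*\mo W^*$. By Lemma \ref{lem:liftN}(1), $C_U$ belongs to $\Ult(V^3,U^*)$. It is a subset of $\kappa^+$, so it also belongs to $\Ult(V^3,W^*)$. Therefore
\[
C_U\in M_W[G^2][g_W]\subset V^2[g_W].
\]
The last model is a generic extension of $V^2$ by $\Code(\{(a_{U'},\ell_{U'})\mid U'\preceq W\})$, and in it $C_U$ obeys $(a_U,\ell_U)$. By Lemma \ref{lem:code}(2), $U\preceq W$. Finally, $U\neq W$ because $\mo$ is irreflexive.
\end{proof}

Since $U^*\cap V$ is the original measure $U$, Propositions \ref{prop:all} and \ref{prop:order} complete the proof of Theorem \ref{thm:cut}. \qed

\section{The Main Theorems}\label{sec:main}

Fix a well-founded order $(S,<_S)$, and let $S_{\leq s}=\{t\mid t\leq_S s\}$. To apply Theorem \ref{thm:cut} we need a distinct measure for each $s\in S$. We first assign measures with repetitions allowed, and then separate them by forcing.

\subsection{Presentations}

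\begin{definition}[Presentation]
A \emph{presentation} of $S$ at $\kappa$ is a system $\la U_s,e_s\mid s\in S\ra$ with the following properties. Each $U_s$ is a measure, and $e_s$ is a bijection from a cardinal $\mu_s\leq\kappa^+$ onto $S_{\leq s}$. Writing $e_{t,s}=e_s^{-1}\circ e_t:\mu_t\to\mu_s$ for $t<_Ss$, the set
\[
d_s=\{(e_s^{-1}(t),U_t,e_{t,s})\mid t<_Ss\}
\]
belongs to $M_{U_s}$.
\end{definition}

\begin{lemma}\label{lem:present}
$S$ has a presentation at $\kappa$ in each of the following cases.
\begin{enumerate}
\item Every element of $S$ has at most $\kappa^+$ predecessors, and every subset of $\kappa^+$ belongs to the ultrapower by some measure.
\item Every element of $S$ has at most $\kappa$ predecessors, and there is a $\mo$-increasing sequence of measures of length $\rank(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the bijections $e_s$ arbitrarily. In case (1), choose $U_s$ by recursion on $<_S$. Once the $U_t$, $t<_Ss$, are known, $d_s$ is an element of $H(\kappa^{++})$, because $2^\kappa=\kappa^+$. Take $U_s$ whose ultrapower contains a code for $d_s$.

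In case (2), let $U_s$ be the measure in position $\rank_S(s)$ of the given sequence. Then $d_s$ is a subset of $M_{U_s}$ of size at most $\kappa$, so it belongs to $M_{U_s}$.
\end{proof}

\subsection{The Poset $\po^0$}

\begin{theorem}\label{thm:present}
Suppose that $2^\lambda=\lambda^+$ for all infinite $\lambda\leq\kappa$, and that $S$ has a presentation at $\kappa$. Then there is a cofinality-preserving generic extension in which $2^\kappa=\kappa^+$ and $\mo(\kappa)\cong S$. If $|S|\leq2^{\kappa^+}$, the continuum function is unchanged.
\end{theorem}

\begin{proof}
Let $\po^0$ be the fusion iteration of type (N) with $\qo_\nu=\Add(\nu^+,1)$, the poset of partial functions of size $\leq\nu$ from $\nu^+$ to $2$. Let $G$ be generic. Over $V[G]$, force with the partial functions of size $\leq\kappa$ from $\kappa^+\times S$ to $2$. This adds functions $g_s:\kappa^+\to2$ for $s\in S$. Call the resulting model $V^0$.

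The second poset is $\kappa^+$-closed and $\kappa^{++}$-c.c. So cofinalities are preserved, and $2^\lambda=\lambda^+$ in $V^0$ for all infinite $\lambda\leq\kappa$. If $|S|\leq2^{\kappa^+}$, the whole continuum function is preserved.

For each cardinal $\mu$ with $1\leq\mu\leq\kappa^+$, let $\pi_\mu:\kappa^+\times\mu\to\kappa^+$ be the bijection induced by G\"odel's ordering of pairs. Define $h_s:\kappa^+\to2$ by
\[
h_s(\pi_{\mu_s}(\alpha,\beta))=g_{e_s(\beta)}(\alpha).
\]
Then $h_s$ is $\Add(\kappa^+,1)$-generic over $V[G]$, and $V[G][h_s]=V[G][\la g_t\mid t\leq_Ss\ra]$. Since $\qo^{U_s}=\Add(\kappa^+,1)^{V[G]}$, Lemma \ref{lem:liftN} gives a measure $W_s=U_s(h_s)$ in $V^0$, where we identify $h_s$ with its filter.

By Lemma \ref{lem:liftN}(1), $g_s$ belongs to the ultrapower by $W_s$. If $s\not\leq_St$, then $g_s\notin V[G][h_t]$, so $g_s$ does not belong to the ultrapower by $W_t$. Hence $s\mapsto W_s$ is injective. Let $\U=\{W_s\mid s\in S\}$, and put $W_t\prec W_s$ if and only if $t<_Ss$.

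We check the assumption of Theorem \ref{thm:cut} in $V^0$. Fix $s\in S$. For $t<_Ss$ we have
\[
h_t(\pi_{\mu_t}(\alpha,\beta))=h_s(\pi_{\mu_s}(\alpha,e_{t,s}(\beta))).
\]
So $M_{U_s}[G][h_s]$, which contains $d_s$, contains the function $e_s^{-1}(t)\mapsto(U_t,h_t)$ for $t<_Ss$. By Lemma \ref{lem:liftN}(2), it also contains the function $e_s^{-1}(t)\mapsto W_t$. It can recover the order from $d_s$, because $t'\leq_St$ if and only if $e_s^{-1}(t')$ is in the range of $e_{t,s}$. Thus $(\{W_t\mid t<_Ss\},\prec)$ belongs to $H(\kappa^{++})$ of this model. By Lemma \ref{lem:liftN}(1), it belongs to $H(\kappa^{++})$ of $\Ult(V^0,W_s)$.

Applying Theorem \ref{thm:cut} in $V^0$, we obtain an extension in which $\mo(\kappa)\cong(\U,\prec)\cong S$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:rank}]
The required extensions exist by Lemma \ref{lem:present} and Theorem \ref{thm:present}. For the converse directions in Theorem \ref{thm:main}, suppose that $\mo(\kappa)\cong S$ and $2^\kappa=\kappa^+$ in a cofinality-preserving extension. There the predecessors of a measure $W$ lie in $j_W(V_\kappa)$, which has size $\kappa^+$. If $\GCH$ holds there, then the number of measures is at most $\kappa^{++}$. Since cardinals are preserved, $S$ satisfies the same bounds in $V$.
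\end{proof}

\subsection{Applications}

Theorem \ref{thm:main} realizes every well-founded order of size $\kappa^+$, which answers Question 1 of \cite{BN2}. Questions 2 and 3 there concern three orders of rank $2$. The order $R_{2,2}$ is the disjoint union of two chains of two elements. For $\gamma\in\{2,\omega\}$, the order $S_{\gamma,2}$ has elements $x_n,y_n$ for $n<\gamma$, and its only relations are $x_m<y_n$ for $m\geq n$.

\begin{corollary}
Let $S$ be one of $R_{2,2}$, $S_{\omega,2}$, $S_{2,2}$. The existence of $\kappa$ with $\mo(\kappa)\cong S$ is equiconsistent with the existence of $\kappa$ with $o(\kappa)=2$. In particular, overlapping extenders are not needed.
\end{corollary}

\begin{proof}
If $\mo(\kappa)\cong S$, then $o(\kappa)=2$. Conversely, if $o(\kappa)=2$, then Mitchell's inner model satisfies $\GCH$ and has measures $U\mo W$ on $\kappa$. Apply Theorem \ref{thm:rank} there.
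\end{proof}

The next application uses the fact that the ground model is arbitrary. We also use the theorem of Menas \cite{Me} that $\GCH$ can be forced, by a class forcing, while preserving supercompactness.

\begin{corollary}
Assume $\GCH$, and let $U$ be a normal measure on $\kappa$. There is an extension preserving cofinalities and $\GCH$ in which $\kappa$ carries exactly one normal measure, and this measure extends $U$. Consequently, if a supercompact cardinal is consistent, then it is consistent that there is a supercompact cardinal and the least measurable cardinal carries a unique normal measure.
\end{corollary}

\begin{proof}
For the first statement, apply Theorem \ref{thm:cut} with $\U=\{U\}$. For the second, start with $\GCH$ and a supercompact cardinal, and do this at the least measurable $\kappa$. The forcing is small relative to the supercompact cardinal, so Fact \ref{fact:LS} applies. By Fact \ref{fact:gap}, no cardinal below $\kappa$ becomes measurable.
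\end{proof}

If cardinals may be collapsed, no restriction on the order remains.

\begin{corollary}\label{cor:all}
If $\kappa$ is supercompact, then every well-founded order $S$ is realized at $\kappa$ in some class generic extension.
\end{corollary}

\begin{proof}
By Laver \cite{La}, we may assume that the supercompactness of $\kappa$ is preserved by $\kappa$-directed closed forcing. Collapse $|S|$ to at most $\kappa^+$ by such a forcing, and then force $\GCH$ while preserving supercompactness. Now $|S|\leq\kappa^+$ and $\kappa$ is $(\kappa+2)$-strong, so Theorem \ref{thm:main} applies.
\end{proof}

\section{Open Questions}\label{sec:open}

Our arguments use $2^\kappa=\kappa^+$ throughout, and leave the following questions open.

\medskip
\noindent{\bf Question 1.} Suppose that $\GCH$ holds and $\kappa$ is strong. Is every well-founded order realized at $\kappa$ in a cofinality-preserving extension? An element with more than $\kappa^+$ predecessors would require $2^\kappa>\kappa^+$.

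\medskip
\noindent{\bf Question 2.} Theorem \ref{thm:main} is optimal for its class of orders as a whole. For a single order in which some element has $\kappa^+$ predecessors, what is the weakest assumption on the ground model under which it can be realized?

\medskip
\noindent{\bf Question 3.} Which well-founded orders can be realized at a cardinal that remains supercompact? The case of a linear order is a question of Goldberg \cite{Go}.

\end{document}
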